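\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Tight Bounds for Non-Adaptive Turnstile Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A turnstile streaming algorithm for a vector $x\in\Z^n$ is {\em non-adaptive} if the memory cells probed by an update depend only on the updated index and on coins tossed in advance. We determine the cell probe update time of such algorithms, given a sufficiently large polylogarithmic amount of space, for every failure probability $1/\poly(n)\le\delta\le 1/3$. It is $\Theta(\sqrt{\log n/\log\log n})$ for heavy hitters, and
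$$\Theta\left(1+\min\left\{\frac{\log(1/\delta)}{\log\log n},\ \sqrt{\frac{\log n}{\log\log n}}\right\}\right)$$
for point query and $\ell_2$ estimation. This closes the gaps left for these problems by Larsen, Nelson and Nguyen (STOC 2015). At constant $\delta$ no super-constant lower bound was known for heavy hitters, and at $\delta=1/\poly(n)$ our algorithm improves the previous non-adaptive update time quadratically.
\end{abstract}

\section{Introduction}
In the {\em turnstile model} a vector $x\in\Z^n$ starts at zero and receives updates $(i,\Delta)$, each of which adds $\Delta$ to $x_i$. The number of updates and every $|\Delta|$ are at most $n^c$, for a constant $c\ge1$. An algorithm has $S$ memory cells of $w=\Theta(\log n)$ bits, and its {\em update time} $t$ is the largest number of cells that one update reads or writes. Computation and access to the algorithm's coins are free.

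Following Larsen, Nelson and Nguyen \cite{LNN15}, an algorithm is {\em non-adaptive} if the set of cells probed by $(i,\Delta)$ is determined by $i$ and by coins tossed before the stream begins. What it writes there may depend arbitrarily on what it reads, and queries are unrestricted. Every linear sketch $\Pi x$ is non-adaptive, with update time equal to the column sparsity of $\Pi$.

We consider three of the problems studied in \cite{LNN15}, with a fixed accuracy $\eps\in(0,1/4]$. For each stream and each query, the answer must be correct with probability at least $1-\delta$.
\begin{itemize}
\item {\em Point query:} given $i$, return $x_i\pm\eps\|x\|_1$.
\item {\em $\ell_2$ estimation:} return $\|x\|_2\pm\eps\|x\|_1$.
\item {\em Heavy hitter:} return an index $i$ with $|x_i|\ge\|x\|_\infty-\eps\|x\|_1$.
\end{itemize}

The best non-adaptive algorithms known to us are hashing sketches \cite{CCF04,CM05,TZ12}. With $\log n$ buckets per repetition and a median over repetitions, they solve the first two problems with $t=O(1+\log(1/\delta)/\log\log n)$. For $\delta\ge1/\poly(n)$, querying every index then gives $t=O(\log n/\log\log n)$ for heavy hitters. Alman and Yu \cite{AY20} obtained $O(\log^{0.582}n)$ time on a word RAM, and less in the cell probe model, but their updates are adaptive.

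In the other direction, \cite{LNN15} showed that deterministic non-adaptive algorithms need $t=\Omega(\log n/\log(eS/t))$. For randomized algorithms with $\delta\ge1/\poly(n)$, their bound for the first two problems is
$$t=\Omega\left(\frac{\log(1/\delta)}{\sqrt{\log n\cdot\log(eS/t)}}\right),$$
and their bound for heavy hitters is at best $\Omega(\sqrt{\log(1/\delta)/\log(eS/t)})$. Thus at $\delta=1/\poly(n)$ and polylogarithmic space there is a quadratic gap. The displayed bound is trivial when $\log(1/\delta)\le\sqrt{\log n}$, and the heavy hitter bound is trivial at constant $\delta$. Two questions motivated that work: whether the $\log(1/\delta)$ overhead of independent repetition is necessary, and whether heavy hitters need nearly logarithmic update time. We answer both for non-adaptive algorithms.

\paragraph{Our contribution I:} For every $S\ge2$ and $\delta\le1/3$, point query and $\ell_2$ estimation require
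$$t=\Omega\left(\min\left\{\frac{\log(1/\delta)}{\log S},\ \sqrt{\frac{\log n}{\log S}}\right\}\right).$$
Heavy hitters require $t=\Omega(\sqrt{\log n/\log S})$ already at $\delta=1/3$ (Theorem~\ref{thm:lower}).

\paragraph{Our contribution II:} Any linear sketch with $O(\log n)$ rows and entries in $\{-1,0,1\}$ can be maintained non-adaptively with $t=O(\sqrt{\log n/\log\log n})$, using $O(\log^{2.3}n)$ cells and failing with probability $1/\poly(n)$ (Theorem~\ref{thm:upper}).

\bigskip

Together these give the bounds in the abstract whenever $\log^3n\le S\le\poly(\log n)$. Independent repetition is therefore optimal until $\log(1/\delta)$ reaches about $\sqrt{\log n\log\log n}$. From there down to $\delta=1/\poly(n)$, the update time stops growing. We do not obtain a matching algorithm for $S=\Theta(\log n)$ or for the whole range of super-polylogarithmic $S$. Our upper bound counts probes, not word RAM instructions.

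The lower bound starts from Nelson and Nguyen's argument for sparse oblivious subspace embeddings \cite{NN14}. They fix the matrix by Yao's principle, draw random standard basis vectors, and use nonuniform balls and bins to force several of them onto one row. Here a bin is a set of $t$ probed cells, as in the cell sampling argument of \cite{LNN15}. That argument charges the small probability of a collision to $\delta$. We charge it to the length of the stream instead. The stream begins with many random batches of updates, which are later cancelled. Some batches fall into a single bin, and the algorithm must then forget most of their values. We show that this leaves the coordinates in a bin linearly dependent, as far as the algorithm can tell.

That step uses the entropy increments of a random walk, an idea of Kaimanovich and Vershik \cite{KV83}. It is in the spirit of reductions from streaming algorithms to linear sketches \cite{LNW14,HLY19}, although we do not invoke one. Adding noise to limit the useful precision of a measurement is standard in sparse recovery \cite{PW11}.

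The algorithm is designed so that the same collisions are its only bottleneck. It stores pending updates in a hash table with a stash \cite{KMW09}, whose overflow probability matches the balls and bins bound. Buffering updates and applying them by packed matrix multiplication is due to \cite{AY20}. We perform this work in a random order, dictated by the indices that happen to arrive.

\subsection{Notation}
Logarithms are base $2$, $[n]=\{1,\ldots,n\}$, and $e_i$ is the $i$th standard basis vector. We assume that $n$ is large. Hidden constants may depend on $c$, $\eps$ and the ratio $w/\log n$. An {\em $a$-set} is a subset of $[n]$ of size $a$. For $J\subseteq[n]$, a vector in $[n]^J$ or $[0,\nu]^J$ is extended by zeros outside $J$. Floors of vectors are taken entrywise. We write $H(\cdot)$ for entropy and $I(\cdot\,;\cdot)$ for mutual information.

For a random vector $Y$ and a fixed $v\in\R^n$, let $D_Y(v)$ be the total variation distance between $Y$ and $Y+v$. Then
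$$D_Y(-v)=D_Y(v),\qquad D_Y(v+v')\le D_Y(v)+D_Y(v'),$$
and adding an independent vector to $Y$ cannot increase $D_Y(v)$. If $Y$ is uniform on $[0,\nu]^J$ and $v$ is supported on $J$, then $D_Y(v)\le\|v\|_1/\nu$.

\section{Update time lower bound}

Fix a non-adaptive algorithm with $\delta\le1/3$ for one of the three problems. We may assume that $w\ge\log n$ and that every update probes exactly $t\ge1$ cells. For now suppose that the algorithm handles streams whose length and increments are at most $n^{18}$. We remove this assumption at the end of the section.

Put $\lambda=\log n$ for heavy hitters, and $\lambda=\min\{\log(1/\delta),\log n\}$ for the other two problems. Let $M=n^5$, and call $x$ a {\em spike at $i$} if $\|x-Me_i\|_1\le M/10$. The following lemma is the only place where correctness is used.

\begin{lemma}\label{lem:list}
From the coins and the memory one can compute a list $\cL\subseteq[n]$, always of size at most $11n2^{-\lambda}$, with the following property. After any stream of fewer than $n^{18}$ updates whose final vector is a spike at $i$, we have $\Pr(i\in\cL)\ge1/2$.
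\end{lemma}
\begin{proof}
For heavy hitters the only correct answer is $i$, and $\cL$ consists of the answer given.

For point query, list each $j$ whose answer exceeds $M/2$. A correct answer is at least $0.625M$ if $j=i$, and at most $0.375M$ otherwise. For $\ell_2$ estimation, apply the update $(j,-M)$ to a copy of the memory, and list $j$ if the estimate is below $M/2$. A correct estimate is at most $0.125M$ if $j=i$, and at least $(\sqrt2-0.625)M$ otherwise.

In both cases $i$ is listed with probability at least $2/3$, and the expected number of other listed indices is at most $\delta n$. Replace the list by the empty list if its size exceeds $1+10\delta n$. By Markov's inequality this happens with probability at most $1/10$. Finally, $1+10\delta n\le11n2^{-\lambda}$.
\end{proof}

We assume from here on that
\begin{equation}\label{eq:assume}
t^2\log S\le c_0\log n
\end{equation}
for a small constant $c_0>0$, and aim to show that $\lambda=O(t\log S)$. Set
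$$a=\left\lceil\frac{tw+2}{\log n}\right\rceil,\qquad b=\left\lceil\frac{Sw+2}{\log n}\right\rceil,\qquad N=10^4b,\qquad K=S^t.$$
Then $2\le a\le b$, $a=O(t)$ and $N=O(S)$. If $c_0$ is small enough, \eqref{eq:assume} gives
\begin{equation}\label{eq:small}
N\le n^{0.1},\qquad (200K)^a\le\sqrt n .
\end{equation}

A {\em batch} is generated as follows. With probability $1/2$ let $J=[n]$, and otherwise let $J$ be a uniform $a$-set. Draw $u$ uniformly from $[n]^J$, and issue the updates $(j,-u_j)$ for $j\in J$ in increasing order. The hard stream has two parts.
\begin{enumerate}
\item Let $L=n^{16}$ and draw $\tau$ uniformly from $[L]$. Issue $\tau-1$ independent batches, and let $Z$ be the sum of their vectors $u$.
\item Independently draw a uniform index $i$, a uniform $N$-set $P$, and uniform vectors $g\in[0,n^3]^n$ and $\xi\in[0,M/(20N)]^P$. Put $X=Z+g+\xi$. For $j=1,\ldots,n$, issue the update $(j,\lfloor X+Me_i\rfloor_j)$.
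\end{enumerate}
The length and the increments are less than $n^{18}$. The final vector is $Me_i+\lfloor g+\xi\rfloor$, which is a spike at $i$ because $n^4+M/20\le M/10$. This distribution does not depend on the algorithm's coins. By Lemma~\ref{lem:list} and averaging, we can therefore fix the coins so that
\begin{equation}\label{eq:yao}
\Pr(i\in\cL)\ge1/2
\end{equation}
over the hard stream. Two indices are now in the same {\em bin} if they probe the same set of cells. There are at most $K$ bins.

The {\em view} $V$ consists of $\tau$ and, for each of the $\tau-1$ batches, its set $J$ and the memory state after it. The final memory state is a function of $V$ and $X+Me_i$. Given $V$ and a set $J$, let $u\in[n]^J$ be uniform and independent of $Z$. Let $\sigma(u)$ be the memory state that would result if the batch $u$ followed the first part of the stream. Define
$$\kappa(J)=I\big(u\,;\,Z+u\ \big|\ \sigma(u)\big),$$
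computed with the conditional law of $Z$ given $V$. Call $J$ {\em cheap} if $\kappa(J)\le n^{-13}$.

\begin{lemma}\label{lem:cheap}
With probability at least $0.99$ over $V$, the set $[n]$ is cheap, and so are all but a $1/n$ fraction of the $a$-sets.
\end{lemma}
\begin{proof}
Run $L$ batches $(J_r,u_r)$. Let $Z_r=u_1+\cdots+u_r$, and let $V_r$ record the sets and the memory states of the first $r$ batches. Given $V_{r-1}$, the pair $(J_r,u_r)$ is independent of $Z_{r-1}$ and determines $V_r$. Hence $H(Z_r\mid u_r,V_r)=H(Z_{r-1}\mid V_{r-1})$, that is,
$$I(u_r;Z_r\mid V_r)=H(Z_r\mid V_r)-H(Z_{r-1}\mid V_{r-1}).$$
The left side is the expectation of $\kappa(J_r)$ when the view is $V_{r-1}$. Averaging over $r\in[L]$ and telescoping gives
$$\E_V\Big[\tfrac12\kappa([n])+\tfrac12\E_{|J|=a}\kappa(J)\Big]=\frac{H(Z_L\mid V_L)}{L}\le\frac{n\log(Ln+1)}{L}\le\frac{18\log n}{n^{15}}.$$
So with probability at least $0.99$ we have $\kappa([n])+\E_{|J|=a}\kappa(J)\le n^{-14}$. A second application of Markov's inequality, now over $J$, finishes the proof.
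\end{proof}

Fix a view $V$ as in Lemma~\ref{lem:cheap}, and condition on it. Say that an index $j$ is {\em spanned} by a set $B$ if there is a vector $y$ supported on $B$, with $\|y\|_\infty\le1$, such that
\begin{equation}\label{eq:span}
D_{Z+g}\big(\alpha(e_j-y)\big)\le1/n\qquad\text{for all real }|\alpha|\le M.
\end{equation}

\begin{lemma}\label{lem:relation}
Let $T$ be either any $b$-set, or a cheap $a$-set contained in one bin. Then some $j\in T$ is spanned by $T\setminus\{j\}$.
\end{lemma}
\begin{proof}
Take $J=[n]$ in the first case and $J=T$ in the second, so that $J$ is cheap. As $u$ ranges over $[n]^J$, the state $\sigma(u)$ takes at most $2^{Sw}$ values in the first case. It takes at most $2^{tw}$ values in the second, since only $t$ fixed cells can change. In both cases it takes at most $n^{|T|}/4$ values.

For a state $\sigma$, let $\mu_\sigma$ be the law of $Z+u'$, where $u'$ is uniform subject to $\sigma(u')=\sigma$ and is independent of $Z$. Then $\kappa(J)$ is the average over $u$ of the relative entropy of $Z+u$ with respect to $\mu_{\sigma(u)}$. By Markov's and Pinsker's inequalities, for at least half of all $u$ these two laws are within total variation distance $n^{-6.5}$. Call such $u$ good.

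There are at least $n^{|J|}/2$ good vectors, while the pair $(\sigma(u),u_{J\setminus T})$ takes at most $n^{|J|}/4$ values. So two distinct good vectors give the same pair. Their difference $d$ is a nonzero integer vector supported on $T$, with $\|d\|_\infty\le n$ and $D_Z(d)\le2n^{-6.5}$.

Choose $j$ maximizing $|d_j|$, and write $d/d_j=e_j-y$. Then $y$ is supported on $T\setminus\{j\}$ and $\|y\|_\infty\le1$. For $|\alpha|\le M$, write $\alpha/d_j=z+f$ with $z$ an integer, $|z|\le M$ and $|f|\le1$. Since $|T|\le n^{0.1}$,
$$D_{Z+g}\big(\alpha(e_j-y)\big)\le|z|\,D_Z(d)+D_g(fd)\le2n^{-1.5}+n^{1.1}/n^3\le1/n.\qedhere$$
\end{proof}

We apply the first case of Lemma~\ref{lem:relation} to the support $P$ of the noise $\xi$. Call $j$ {\em masked} if $j\in P$ or $j$ is spanned by $P$.

\begin{lemma}\label{lem:masked}
With probability at least $0.99$ over $P$, at most $n/100$ indices are not masked. Given $P$, every masked $j$ satisfies
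$$D_X(\alpha e_j)\le\frac1n+\frac{20N^2|\alpha|}{M}\qquad\text{for all }|\alpha|\le M.$$
\end{lemma}
\begin{proof}
In any $(N+1)$-set, fewer than $b$ elements fail to be spanned by the other $N$. Otherwise we could apply Lemma~\ref{lem:relation} to $b$ of the failing elements. If $j$ is uniform outside $P$, then given $P\cup\{j\}$ it is uniform in that set. So the expected fraction of unmasked indices is at most $b/(N+1)\le10^{-4}$, and the first claim follows from Markov's inequality.

For the second claim, take $y$ supported on $P$ as in \eqref{eq:span}, with $y=e_j$ if $j\in P$. Then $\|y\|_1\le N$, and
$$D_X(\alpha e_j)\le D_{Z+g}\big(\alpha(e_j-y)\big)+D_\xi(\alpha y)\le\frac1n+\frac{|\alpha|N}{M/(20N)}.\qedhere$$
\end{proof}

Fix and condition on a set $P$ as in Lemma~\ref{lem:masked}. The next lemma is the balls and bins step. The bins may have very different sizes, but any large set of indices contains a large part of one bin, and a random $a$-set lands in that part often enough.

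\begin{lemma}\label{lem:cover}
There is a family of at most $400aK$ sets, each consisting of $a-1$ masked indices, such that at least $0.98n$ indices are spanned by a member of the family.
\end{lemma}
\begin{proof}
We build the family greedily. Suppose that at least $n/100$ masked indices are not yet spanned by a member. Then some bin contains a set $G$ of at least $n/(100K)$ of them. By \eqref{eq:small} we have $|G|\ge2a$, and a uniform $a$-set lies in $G$ with probability at least
$$\left(\frac{|G|}{2n}\right)^a\ge(200K)^{-a}\ge n^{-1/2}.$$
Only a $1/n$ fraction of all $a$-sets are not cheap, so at least half of the $a$-subsets of $G$ are cheap. By Lemma~\ref{lem:relation}, each of these has the form $B\cup\{j\}$ with $j$ spanned by $B$. Averaging over $B$, some $(a-1)$-subset of $G$ spans at least
$$\frac12\binom{|G|}{a}\Big/\binom{|G|}{a-1}=\frac{|G|-a+1}{2a}\ge\frac n{400aK}$$
indices of $G$. Add it to the family.

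The process stops after at most $400aK$ steps. At that point the indices not spanned by a member are fewer than $n/100$ masked ones and at most $n/100$ unmasked ones.
\end{proof}

We can now put the lemmas together.

\begin{theorem}\label{thm:lower}
Consider a non-adaptive algorithm with $S\ge2$ cells and failure probability $\delta\le1/3$ on streams of at most $n$ updates with $|\Delta|\le n$. If it solves point query or $\ell_2$ estimation, then
$$t=\Omega\left(\min\left\{\frac{\log(1/\delta)}{\log S},\ \sqrt{\frac{\log n}{\log S}}\right\}\right).$$
If it solves the heavy hitter problem, then $t=\Omega(\sqrt{\log n/\log S})$.
\end{theorem}
\begin{proof}
First keep the assumptions made so far, including \eqref{eq:assume}, and the fixed $V$ and $P$. Call the indices spanned in Lemma~\ref{lem:cover} covered. For each covered $j$, choose a vector $y(j)$ satisfying \eqref{eq:span} and supported on a member of the family. Round its entries toward zero to multiples of $\theta=1/(2000aN^2)$, and call the result $\hat y(j)$. The number of distinct vectors $\hat y(j)$ is at most
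$$Q=400aK\,(2/\theta+1)^a=2^{O(t\log S)}.$$
The vector $M(y(j)-\hat y(j))$ has at most $a-1$ nonzero entries. Each is at a masked index and has magnitude at most $M\theta$. By \eqref{eq:span} and Lemma~\ref{lem:masked},
\begin{equation}\label{eq:close}
D_X\big(Me_j-M\hat y(j)\big)\le\frac1n+(a-1)\left(\frac1n+20N^2\theta\right)\le\frac1{50}.
\end{equation}

For $v\in\R^n$, let $\cL(v)$ be the list obtained when the second part of the stream issues the entries of $\lfloor v\rfloor$. Take it to be empty if these are not legal increments. The index $i$ is uniform and independent of $X$, so \eqref{eq:close} gives
\begin{align*}
\Pr\big(i\in\cL(X+Me_i)\big)&\le0.02+\frac1{50}+\frac1n\sum_{j\text{ covered}}\Pr\big(j\in\cL(X+M\hat y(j))\big)\\
&\le0.04+11\,Q\,2^{-\lambda}.
\end{align*}
In the last step we grouped the indices by the value of $\hat y(j)$. Each group contributes at most the expected size of one list.

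The excluded choices of $V$ and $P$ have total probability at most $0.02$. Comparing with \eqref{eq:yao}, we get $1/2\le0.06+11Q2^{-\lambda}$, and so $\lambda=O(t\log S)$. Thus either \eqref{eq:assume} fails or $t=\Omega(\lambda/\log S)$. When $\lambda=\log n$, the second alternative and $t\ge1$ also give $t=\Omega(\sqrt{\log n/\log S})$. This proves both bounds for algorithms that handle length and increments up to $n^{18}$.

For the theorem as stated, restrict the algorithm to the first $n'=\lfloor n^{1/18}\rfloor$ coordinates. Since $\log n'=\Theta(\log n)$ and $w=\Theta(\log n')$, only the constants change.
\end{proof}

\section{Update time upper bound}
In this section we maintain $Ax$ for a matrix $A\in\{-1,0,1\}^{R\times n}$ with $R=O(\log n)$, which is determined by the coins. Let $C$ be a large constant, and put
$$s=\left\lceil C\sqrt{w/\log w}\,\right\rceil,\qquad k=\lceil w^{1/5}\rceil.$$
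A {\em page} is a group of $O(s)$ cells, and so holds $O(sw)$ bits. In Section~\ref{sec:empty} we divide the work of applying buffered updates into tasks, each touching a constant number of pages. In Section~\ref{sec:fill} we describe the algorithm, and in Section~\ref{sec:combine} we analyze it.

\subsection{Emptying a buffer}\label{sec:empty}
The entries of $Ax$ have magnitude at most $n^{2c}$. Choose distinct primes $q_1,\ldots,q_k$ of $O(w/k)$ bits each, with product greater than $2n^{2c}$. They exist by Bertrand's postulate, since $k=O(w/k)$. By the Chinese remainder theorem it suffices to maintain $Ax$ modulo each $q_p$.

Split the rows of $A$ into $G=\lceil R/(sk)\rceil$ groups of at most $sk$ rows, and let $A_g$ be the submatrix for group $g$. For each $g\in[G]$ and $p\in[k]$ there is a {\em counter page} $Y_{g,p}$, initially zero. It holds one residue modulo $q_p$ for each row of the group, which takes $sk\cdot O(w/k)=O(sw)$ bits.

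Time will be divided into epochs numbered $1,2,\ldots$. A {\em buffer} consists of the following parts, all initially zero.
\begin{itemize}
\item Pages $E_1,\ldots,E_k$, each with $s$ {\em slots}. A slot holds an index, a value and an epoch number, in $O(1)$ cells.
\item Pages $U_1,\ldots,U_k$, where $U_p$ holds $sk$ residues modulo $q_p$.
\item Pages $W_1,\ldots,W_G$, each holding a matrix over $\{-1,0,1\}$ with $sk$ columns and at most $sk$ rows. This fits because $sk^2=O(w)$.
\item A {\em control record}, holding an epoch number called the {\em stamp} and one mark bit for each task below.
\end{itemize}
A slot is {\em live} if its epoch number exceeds the stamp of its buffer. A buffer has three kinds of tasks.
\begin{enumerate}
\item For $h,p\in[k]$: reduce the values in $E_h$ modulo $q_p$, and write them in the corresponding positions of $U_p$.
\item For $h\in[k]$ and $g\in[G]$: for each slot of $E_h$, with index $i$, write $A_ge_i$ in the corresponding column of $W_g$.
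\item For $g\in[G]$ and $p\in[k]$: add $W_gU_p$ to $Y_{g,p}$ modulo $q_p$.
\end{enumerate}
In the first two kinds, zeros are written for slots that are not live. The number of tasks is
$$T=k^2+2kG=O(w/s),$$
so the control record occupies $O(1)$ cells. Each task, together with the control record, touches a fixed set of $O(s)$ cells.

To {\em attempt} a task is to execute and mark it, except in three cases, in which nothing happens:
\begin{itemize}
\item the task is already marked;
\item it is of the third kind, and some task of the first two kinds is unmarked;
\item the stamp of the buffer equals the current epoch number.
\end{itemize}
When all its tasks are marked, the buffer is {\em finished}: its stamp is set to the current epoch number and its marks are cleared.

\subsection{Filling the buffers}\label{sec:fill}
The buffers are divided into two identical halves. In each epoch one half is {\em filling} and the other is {\em draining}, and the roles alternate. Each half has $\beta=\lceil w^{2.1}/(sk)\rceil$ ordinary buffers, and hence at least $w^{2.1}$ ordinary slots. It also has one special buffer, whose page $E_1$ is called the {\em stash}.

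In epoch $r$, a buffer of the filling half is {\em available} if its stamp is $r-1$. A slot is {\em free} if it is not live and its buffer is available. A header stores the epoch number and the number of distinct indices seen in the epoch.

Independently for each index $i$, the coins specify the following uniform and independent choices, which are used for both halves:
\begin{itemize}
\item positions $h_1(i),\ldots,h_s(i)$ among the ordinary slots;
\item a task $f(i)$ among the $\beta T$ tasks of the ordinary buffers;
\item a task $f'(i)$ among the $T$ tasks of the special buffer.
\end{itemize}
The update $(i,\Delta)$ is processed as follows.
\begin{enumerate}
\item In the filling half, search the slots $h_1(i),\ldots,h_s(i)$ and the stash for a slot with index $i$ and the current epoch number. If there is one, add $\Delta$ to its value and stop.
\item If $2w^2$ distinct indices have already been seen in this epoch, start the next epoch. Declare failure if the special buffer of the new filling half is not available.
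\item Increase the count of distinct indices. Write $i$, $\Delta$ and the epoch number in the first free slot among $h_1(i),\ldots,h_s(i)$ in the filling half. If none is free, use a free slot of the stash. If the stash is full, declare failure.
\item Attempt the tasks $f(i)$ and $f'(i)$ in the draining half.
\end{enumerate}
Whichever steps are taken, the update probes the header and, in {\em both} halves, the stash, the slots $h_1(i),\ldots,h_s(i)$, the control records of their buffers, and the cells of $f(i)$ and $f'(i)$. These are $O(s)$ cells determined by $i$ and the coins. The algorithm is therefore non-adaptive.

\begin{lemma}\label{lem:invariant}
Until failure is declared, $Ax$ can be computed from the memory after every update.
\end{lemma}
\begin{proof}
We claim that for all $g$ and $p$,
$$A_gx\equiv Y_{g,p}+\sum_{(i,v)}v\,A_ge_i\pmod{q_p}.$$
The sum is over the index--value pairs in the live slots of all buffers whose third-kind task $(g,p)$ is unmarked.

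Slots are written only in available buffers, and these have no marks. So steps 1 and 3 preserve the identity, and the slots of a buffer do not change between its first mark and its finishing. It follows that when task $(g,p)$ is executed, $W_gU_p$ is exactly the buffer's contribution to the sum. This contribution moves to $Y_{g,p}$. When a buffer is finished, all its slots cease to be live, so clearing its marks changes nothing. This proves the claim, and the Chinese remainder theorem recovers $Ax$.
\end{proof}

\subsection{Combining the two parts}\label{sec:combine}
Fix a stream. Until failure, step 1 recognizes exactly the indices already seen in the current epoch. The epochs are thus determined by the stream alone: each is a maximal run containing at most $2w^2$ distinct indices. All marks and stamps are determined by the epochs and by $f$ and $f'$. In particular they do not depend on $h_1,\ldots,h_s$.

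We use this description to define epochs, marks and stamps for the whole stream, whether or not a failure occurs. Each epoch is analyzed separately, so it does not matter that an index may recur in many epochs.

\begin{lemma}\label{lem:drain}
Fix an epoch other than the last. With probability $1-n^{-\omega(1)}$, the special buffer and all but at most $2w$ ordinary buffers of the draining half are finished during this epoch.
\end{lemma}
\begin{proof}
Split the $2w^2$ distinct indices of the epoch into two groups of $w^2$, in order of first appearance. Suppose that every task of a buffer is drawn by both groups. Then the buffer is finished, whatever its initial marks: the first group completes the first two kinds of task, and the second group completes the third.

Some task of the special buffer is missed by some group with probability at most $2Te^{-w^2/T}=n^{-\omega(1)}$.

For the ordinary buffers, put
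$$\mu=\frac{w^2}{\beta T}=\Omega\left(\frac{ks^2}{w^{1.1}}\right)=\Omega\left(\frac{w^{0.1}}{\log w}\right).$$
A group misses a given set of $w$ tasks with probability at most $e^{-w\mu}$. There are at most $(\beta T)^w=e^{O(w\log w)}$ such sets. So with probability $1-n^{-\omega(1)}$, each group misses fewer than $w$ tasks. These tasks belong to at most $2w$ buffers in total.
\end{proof}

\begin{lemma}\label{lem:stash}
Fix an epoch, and condition on $f$ and $f'$ such that at most $2w$ ordinary buffers of the filling half are unavailable. If $C$ is large enough, then with probability at least $1-n^{-2c-1}$, fewer than $s$ indices of the epoch find no free ordinary slot.
\end{lemma}
\begin{proof}
At the start of the epoch every slot of an available buffer is free. Throughout the epoch, therefore, at most $2w\cdot sk+2w^2\le3w^2$ ordinary slots of the filling half are not free.

Expose the positions $h_1(i),\ldots,h_s(i)$ when $i$ first appears in the epoch. Given the positions of the earlier indices of the epoch, none of these $s$ slots is free with probability at most $(3w^{-0.1})^s$. So the probability that this happens to $s$ of the indices is at most
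$$(2w^2)^s\,(3w^{-0.1})^{s^2}\le2^{-s^2(\log w)/20}\le2^{-C^2w/20}.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:upper}
Let $A\in\{-1,0,1\}^{R\times n}$ with $R=O(\log n)$. There is a non-adaptive algorithm with $O(\log^{2.3}n)$ cells and update time $O(\sqrt{\log n/\log\log n})$ with the following guarantee. For every stream, with probability at least $1-n^{-c}$, the vector $Ax$ can be computed from the memory after every update.
\end{theorem}
\begin{proof}
There are at most $n^c$ epochs, and in the first of them all buffers of the filling half are available. By Lemmas~\ref{lem:drain} and~\ref{lem:stash} and a union bound, failure is declared with probability at most $n^{-c}$. Otherwise Lemma~\ref{lem:invariant} applies.

The update time is $O(s)$. The buffers dominate the space, and they occupy
$$O\big(\beta(k+G)s\big)=O\big(w^{2.1}(1+G/k)\big)=O\big(w^{2.2}\sqrt{\log w}\big)$$
cells.
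\end{proof}

\begin{corollary}
Let $\log^3n\le S\le\poly(\log n)$ and $1/\poly(n)\le\delta\le1/3$. The optimal non-adaptive update time is $\Theta(\sqrt{\log n/\log\log n})$ for heavy hitters. For point query and $\ell_2$ estimation it is
$$\Theta\left(1+\min\left\{\frac{\log(1/\delta)}{\log\log n},\ \sqrt{\frac{\log n}{\log\log n}}\right\}\right).$$
The same holds if the error $\eps\|x\|_1$ in the three problems is replaced by $\eps\|x\|_2$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:lower} gives the lower bounds, and $\|x\|_2\le\|x\|_1$. It remains to achieve error $\eps\|x\|_2$.

Let $A$ have independent uniform $\pm1$ entries. For every fixed $v$ and $0<\eta<1$, we have $\|Av\|_2^2/R=(1\pm\eta)\|v\|_2^2$ except with probability $2e^{-\Omega(\eta^2R)}$ \cite{Ach03}. Apply this with $\eta=\eps/2$ to $x$ and, if $x\ne0$, to the $2n$ vectors $e_i\pm x/\|x\|_2$. For a suitable $R=O(\log n)$, with probability at least $1-\delta/2$ we get $\|Ax\|_2/\sqrt R=(1\pm\eps)\|x\|_2$ and, by polarization,
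$$\langle Ae_i,Ax\rangle/R=x_i\pm(\eps/2)\|x\|_2\qquad\text{for all }i.$$
These estimates solve all three problems. Theorem~\ref{thm:upper}, with $c$ increased if necessary, maintains $Ax$ with failure probability at most $\delta/2$.

For the other term of the minimum, use \textsf{CountSketch} with $\lceil\log n\rceil$ buckets per repetition. One repetition costs one probe of a counter. By Chebyshev's inequality it answers a point query or estimates $\|x\|_2$ within $\eps\|x\|_2$, except with probability $O(1/\log n)$ \cite{CCF04,TZ12}. The median of $O(1+\log(1/\delta)/\log\log n)$ repetitions fails with probability at most $\delta$, and uses $O(\log^2n)$ cells.
\end{proof}

\end{document}
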